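\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\SV}{\mathrm{SV}}
\newcommand{\RFE}{\mathrm{RFE}}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Act}{Act}

\title{Polynomial-Size Hitting Sets for Bounded-Read Formulas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct explicit hitting sets of polynomial size for arithmetic formulas in which each variable occurs at most $k$ times, for every constant $k$. The formulas may have any depth and need not be multilinear, and the construction works in every characteristic. This yields a deterministic polynomial-time blackbox identity test. For unbounded depth, polynomial size was known for read-once formulas and their bounded sums, and quasipolynomial size for multilinear formulas and for $k\le 4$.

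Our generator applies a fixed algebraic power series to the rational function evaluations of Hu, van Melkebeek, and Morgan. The analysis makes their Zoom Lemma quantitative: it compares the order of vanishing of a polynomial before and after a pole of the seed moves to the abscissa of a variable. This lets us reuse three seed variables at all scales of the formula, where earlier analyses spend fresh ones at each scale.
\end{abstract}

\section{Overview}

Polynomial identity testing (PIT) asks whether an arithmetic circuit computes the zero polynomial. Randomness makes the problem easy, and removing the randomness is a central open question that is tied to circuit lower bounds \cite{KI}. A whitebox test may inspect the circuit. A blackbox test may only evaluate it, and thus amounts to a \emph{hitting set}: a set of points that contains a non-root of every nonzero polynomial in the class at hand. Hitting sets usually come from a \emph{generator}, a substitution $G$ of the variables $x_1,\dots,x_n$ by functions of a few \emph{seed} variables. The generator \emph{hits} a class if $f(G)\ne0$ for every nonzero $f$ in the class. Constantly many seed variables and polynomial degree give a hitting set of polynomial size.

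One long line of work bounds the number of times a formula may read each variable.

\begin{definition}[read-$k$ formula]
A \emph{formula} over a field $\FF$ is a rooted binary tree whose leaves are labeled by variables or elements of $\FF$, and whose internal nodes are labeled by $+$ or $\times$. It is \emph{read-$k$} if every variable labels at most $k$ leaves.
\end{definition}

Shpilka and Volkovich \cite{SV} gave quasipolynomial-size hitting sets for sums of constantly many read-once formulas, and Minahan and Volkovich \cite{MV} brought the size down to polynomial. For multilinear read-$k$ formulas, Anderson, van Melkebeek, and Volkovich \cite{AvMV} obtained a polynomial-time whitebox test and hitting sets of size $n^{k^{O(k)}+O(k\log n)}$. Polynomial size is known when the depth is bounded as well \cite{AvMV,ASSS}.

Without multilinearity or a depth bound, progress has come for small values of $k$. Read-2 and read-3 formulas have polynomial-time whitebox tests \cite{MRS} and quasipolynomial-size hitting sets \cite{Prakriya}. Kaplan and Shpilka \cite{KS} recently extended both results to read-4 formulas in characteristic other than 2 and 3. To our knowledge, polynomial-size hitting sets have remained open for every $k\ge2$, even for multilinear read-2 formulas.

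\paragraph{Hitting set.}
We settle the problem for all constants $k$.

\begin{theorem}[hitting set]\label{thm.main}
For every $k\ge1$ there is a constant $c_k$ such that the following holds for every $n\ge2$ and every field $\FF$ with at least $n^{c_k}$ elements. The read-$k$ formulas over $\FF$ in $n$ variables have a hitting set in $\FF^n$ of size at most $n^{c_k}$. Given $n^{c_k}$ distinct field elements, the set can be computed deterministically with $n^{O(c_k)}$ field operations. Over $\mathbb{Q}$ it can be computed in time $n^{O(c_k)}$.
\end{theorem}

Smaller fields are handled in the usual way, by evaluating over an extension. Our bound on $c_k$ is a tower of twos of height $O(k)$.

\paragraph{Algebraic evaluations.}
Associate distinct \emph{abscissas} $a_1,\dots,a_n\in\FF$ with the variables. The generator $\SV^l$ of \cite{SV} substitutes $x_i\gets\sum_{t=1}^l z_tL_i(y_t)$, where the $L_i$ are the Lagrange interpolants for the abscissas. Hu, van Melkebeek, and Morgan \cite{HvMM} showed that, up to rescaling, this amounts to evaluating a univariate rational function at the abscissas, and they called the resulting generator $\RFE$. We use the following instance of $\RFE$, which has two poles $y_1$ and $y_2$:
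\begin{equation}\label{eq.u}
u_i\doteq\frac{z}{y_1-a_i}+\frac{z}{y_2-a_i}.
\end{equation}
We do not substitute $u_i$ itself, but an algebraic function of it.

\begin{definition}[preprocessing series]
Let $\varphi_k(u)=u-u^{k+1}+\cdots$ be the unique power series with constant term zero that satisfies $\varphi_k+\varphi_k^{k+1}=u$.
\end{definition}

The series has integer coefficients, so it makes sense over every field. Our main technical result bounds the order to which a read-$k$ formula can vanish along the resulting substitution.

\begin{theorem}[vanishing order]\label{thm.order}
For every $k\ge1$ there are an integer $l_k$, depending only on $k$, and a bound $E_k=(n+1)^{O(k^3)}$ with the following property. Let $G$ be a generator that hits read-$(k-1)$ formulas, and let $h=G+\SV^{l_k}$, where the two summands and \eqref{eq.u} use disjoint seed variables. For every nonzero $f$ computed by a read-$k$ formula,
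\[
f\bigl(h_1+\varphi_k(u_1),\dots,h_n+\varphi_k(u_n)\bigr)\not\equiv0 \pmod{z^{E_k+1}}.
\]
\end{theorem}

Truncating $\varphi_k$ and inducting on $k$ then gives Theorem~\ref{thm.main}.

\paragraph{Applications.}
The difference of two read-$k$ formulas is read-$2k$. Hence the values on an explicit set of polynomially many points determine the polynomial computed by a read-$k$ formula.

Such interpolating sets are the input to a lifting theorem of Kaplan, Shpilka, and Tal \cite{KST}. In characteristic zero, it turns an interpolating set of size $s$ for a class of degree at most $\Delta$ into a hitting set of size $(s-1)\Delta d+1$ for linear combinations of $r$ many $d$-th powers of members of the class, provided $d+1\ge(r-1)^2$. For powers of read-$k$ formulas in that range, we obtain hitting sets of size $d\cdot n^{O_k(1)}$.

\paragraph{Techniques.}
The Zoom Lemma of \cite{HvMM} lets a pole of the seed approach the abscissa $a_i$, so that the contributions of $x_i$ dominate and cannot cancel against the rest. The difficulty is that the coefficient of $x_i$ depends on the same seed and may vanish at $a_i$. One can avoid this by taking fresh seed variables each time the size of the formula doubles, which is where quasipolynomial bounds come from. We keep the same seed variables and pay a constant factor in the order of vanishing instead. Two inequalities make this possible.
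\begin{itemize}
\item Since $\varphi_k$ is algebraic of degree $k+1$, it cannot satisfy a relation of degree $k$ to high precision. This is a Liouville-type estimate. It implies that the order of a polynomial is at most about $k+1$ times its order after zooming in on any variable.
\item The lowest coefficient in $z$ is a rational function of the pole. It has few poles itself, and therefore few zeros. For a polynomial in $N$ variables and any $p$ candidates for zooming in, the order grows by a factor of at most $1+N/p$ on average.
\end{itemize}

The useful candidates are the variables that are private to a smaller subformula, as their coefficients factor. Private variables may be rare. In that case many variables have more occurrences in the formula than in the subformula, and a weight function that tracks occurrence counts jumps by enough to pay for the factor $N/p$. When there are no private variables at all, the relevant subformulas are read-$(k-1)$, and the shift by $h$ does the job. The second pole is needed because the coefficient of $x_i$ varies with $i$: we hold one pole at $a_i$ and move the other.

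\paragraph{Related work and further research.}
Inducting on $k$, and shifting so that subformulas become nonzero and a monomial of small support appears, are ideas from \cite{SV,AvMV}. Our version, Lemma~\ref{lem.support}, also borrows the passage to monotone read sequences from \cite{AFSSV} and the use of invertible layers from \cite{AGKS}.

Chen and Kao \cite{CK} and Lewin and Vadhan \cite{LV} test identities at truncated algebraic numbers and algebraic power series, respectively. They choose a conjugate at random, whereas we fix one. Deterministic bounds on the order of vanishing appear in the work of Kayal and Saha on sums of square roots \cite{KaySah}, and in recent hitting sets for depth-3 powering circuits and noncommutative models \cite{BLMSSS,OpenAI}. Those bounds come from Wronskians of low-dimensional spaces. Already the read-once formula $x_1\cdots x_n$ has exponentially many independent partial derivatives, and our argument uses no Wronskians.

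The tower in $c_k$ comes only from Lemma~\ref{lem.support}, and we expect that it can be lowered. We do not know whether $\SV^l$ alone hits read-$k$ formulas for some $l$ depending only on $k$. It would also be interesting to allow univariate polynomials of unbounded degree at the leaves.

\paragraph{Organization.}
Section~\ref{s.gen} specifies the generator and derives Theorem~\ref{thm.main} from Theorem~\ref{thm.order}. Section~\ref{s.zoom} develops the quantitative Zoom Lemma, and Section~\ref{s.support} the lemma on monomials of small support. Section~\ref{s.order} proves Theorem~\ref{thm.order}.

\section{Generator}\label{s.gen}

The \emph{support} of a monomial is the set of variables in it. We need one property of $\SV$.

\begin{proposition}[\cite{SV}]\label{prop.sv}
$\SV^l$ hits every polynomial over an extension of $\FF$ that has a monomial with support of size at most $l$.
\end{proposition}
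\begin{proof}
Set one $y_t$ to $a_i$ for each $x_i$ in the support, and set the unused $z_t$ to zero. This restricts the polynomial to the variables in the support, and the restriction is nonzero.
\end{proof}

With $m(\cdot)$ the function from Lemma~\ref{lem.support} below, our parameters are
\begin{equation}\label{eq.param}
\begin{gathered}
l_k\doteq k\cdot m(2k),\qquad \kappa\doteq k\,2^{k+2},\qquad C\doteq 2k(k+1)\kappa,\\
\Gamma\doteq2^{k+4}C^k,\qquad E_k\doteq C\cdot\Gamma^{\lfloor\log_2(k(n+1)^k)\rfloor}.
\end{gathered}
\end{equation}
As $\log\Gamma=O(k^2)$, we have $E_k=(n+1)^{O(k^3)}$.

\begin{definition}[generator]
Let $\bar\varphi_k$ consist of the terms of $\varphi_k$ of degree at most $E_k$. Set $G_0\doteq0$ and
\[
G_k\doteq G_{k-1}+\SV^{l_k}+\bigl(\bar\varphi_k(u_1),\dots,\bar\varphi_k(u_n)\bigr),
\]
where the three summands use disjoint seed variables.
\end{definition}

\begin{proof}[Proof of Theorem~\ref{thm.main} from Theorem~\ref{thm.order}]
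Read-0 formulas compute constants, so $G_0$ hits them. Suppose that $G_{k-1}$ hits read-$(k-1)$ formulas. Every $u_i$ is a multiple of $z$, so replacing $\varphi_k$ by $\bar\varphi_k$ in Theorem~\ref{thm.order} changes nothing modulo $z^{E_k+1}$. Hence $G_k$ hits read-$k$ formulas.

In each of the $k$ copies of \eqref{eq.u}, apply the invertible change of variables $z\gets z\prod_{i}(y_1-a_i)(y_2-a_i)$. This turns $G_k$ into a polynomial map of degree at most $2nE_k$ in $\sum_{r=1}^k(2l_r+3)$ seed variables. A read-$k$ formula $f$ has degree at most $kn$, so $f(G_k)$ has degree at most $2kn^2E_k$. The image under $G_k$ of a grid with side $2kn^2E_k+1$ is therefore a hitting set.

To compute $\bar\varphi_k$, iterate $\varphi\gets u-\varphi^{k+1}$ modulo $u^{E_k+1}$, starting from zero; each round fixes at least one more coefficient. The coefficients are signed Fuss--Catalan numbers and have $O(kE_k)$ bits. Over $\mathbb{Q}$ we take the abscissas and the grid to be initial segments of the positive integers, so all numbers have polynomial length.
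\end{proof}

\section{Zoom Lemma}\label{s.zoom}

Fix $k\ge1$ and write $\varphi=\varphi_k$. In this section $h$ is an arbitrary point with coordinates in an extension $\KK$ of $\FF$, and $z,y_1,y_2$ are indeterminates over $\KK$. Zooming in on a variable moves one of the poles next to its abscissa and leaves the variable itself unsubstituted.

\begin{definition}[order]
Let $T\subseteq[n]$ with $|T|\le2$, and let $Q\in\FF[x_1,\dots,x_n]$. Assign to each $i\in T$ its own pole $y_c$, $c\in\{1,2\}$, and set $y_c=a_i+zv_c$ for a fresh indeterminate $v_c$. Substitute $x_l\gets h_l+\varphi(u_l)$ in $Q$ for every $l\notin T$. The result is a power series in $z$ with coefficients in $\KK(y_1,y_2,v_1,v_2)[x_i:i\in T]$. We denote its order in $z$ by $\nu_T(Q)$, which is $\infty$ if the series is zero.
\end{definition}

As \eqref{eq.u} is symmetric in $y_1$ and $y_2$, the assignment of the poles does not matter. We write $\nu$, $\nu_i$, and $\nu_{ij}$ for $T=\emptyset$, $\{i\}$, and $\{i,j\}$. In place of a partial derivative we use
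\[
\nabla_jQ\doteq Q-Q|_{x_j\gets0},
\]
which is nonzero exactly when $Q$ depends on $x_j$, in any characteristic.

\begin{proposition}\label{prop.basic}
The following hold for all polynomials $Q$ and $Q'$.
\begin{enumerate}
\item $\nu_T(Q)\ge0$ and $\nu_T(QQ')=\nu_T(Q)+\nu_T(Q')$.
\item $\nu_T(Q)=0$ if $Q$ remains nonzero upon setting $x_l\gets h_l$ for all $l\notin T$.
\item If $j\in T$, then $\nu_T(Q)\le\nu_T(\nabla_jQ)$.
\item If $j\in T$ and $QQ'$ has degree at most $k$ in $x_j$, then $\nu_T(\nabla_j(QQ'))\le k\,\nu_T(\nabla_jQ)+\nu_T(Q')$.
\end{enumerate}
\end{proposition}
\begin{proof}
Parts 1 and 2 are immediate. Part 3 holds because $\nu_T(Q)$ is the least order among the coefficients of $Q$ as a polynomial in $x_j$.

For part 4, assume that $\delta\doteq\nu_T(\nabla_jQ)$ and $\nu_T(Q')$ are finite, and replace $x_j$ by $x_j/z^\delta$ in both series. Some term of $Q$ that involves $x_j$ now has order at most zero, while the terms without $x_j$ have order at least zero. Thus $Q$ has order at most zero and its lowest coefficient involves $x_j$. The order of $Q'$ has not gone up. So the product has order at most $\nu_T(Q')$, and its lowest coefficient involves $x_j^d$ for some $1\le d\le k$. Undoing the replacement raises the order of that term by $d\delta\le k\delta$.
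\end{proof}

The next lemma gives the two inequalities from the overview. We write $t^+$ for $\max(t,0)$.

\begin{lemma}[quantitative Zoom Lemma]\label{lem.zoom}
Let $T\subseteq[n]$ with $|T|\le1$. Let $Q$ depend on at most $N$ variables and have degree at most $k$ in each.
\begin{enumerate}
\item[(a)] For every $i\notin T$, we have $\nu_T(Q)+1\le(k+1)\bigl(\nu_{T\cup\{i\}}(Q)+1\bigr)$.
\item[(b)] If $\nu_T(Q)$ is finite, then $\sum_{i\notin T}\bigl(\nu_{T\cup\{i\}}(Q)-\nu_T(Q)\bigr)^+\le N\,\nu_T(Q)$.
\end{enumerate}
\end{lemma}

Both parts come from the change of coordinates $\eta=y-a_i$, $w=z/\eta$. The order before zooming in becomes the order in $w$, and the order after zooming in becomes the order in $\eta$.

\begin{proof}
Let $y$ be a pole that is not assigned to $T$. Let $\LL$ be the field generated over $\KK$ by the indeterminates other than $y$ and $z$ that occur in the definition of $\nu_T$. For $l\notin T$ we have $u_l=z/(y-a_l)+z\beta_l(z)$ with $\beta_l\in\LL[[z]]$. Write the series that defines $e\doteq\nu_T(Q)$ as
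\begin{equation}\label{eq.series}
\sum_{d\ge0}r_d(y)\,z^d,\qquad r_d\in\LL(y).
\end{equation}
Each $r_d$ is a polynomial of degree at most $d$ in at most $N$ of the functions $1/(y-a_l)$. If $e$ is finite, then $r_e$ is nonzero and, after clearing denominators, has degree at most $Ne$. So it has at most $Ne$ zeros, counted with multiplicity.

Fix $i\notin T$, put $\eta\doteq y-a_i$, and write $Q=\sum_{d=0}^kQ_dx_i^d$ with $Q_d$ free of $x_i$. The substitution turns $Q_d$ into a series $q_d(\eta,z)\in\LL[[\eta,z]]$. Zooming in on $x_i$ sets $\eta=zv$ for a fresh $v$. Hence $\mu\doteq\nu_{T\cup\{i\}}(Q)$ is the least total degree of a monomial in $q_0,\dots,q_k$. If $\mu=\infty$, then all $q_d$ vanish and $e=\infty$, so there is nothing to prove. Assume that $\mu$ is finite.

Substitute $z=\eta w$, which maps \eqref{eq.series} to $\sum_d\eta^dr_d(a_i+\eta)\,w^d\in\LL((\eta))[[w]]$. The value of $x_i$ becomes $h_i+\varphi(w+\eta w\beta_i(\eta w))$. This lies in $\LL[[\eta,w]]$ and equals $h_i+\varphi(w)$ modulo $\eta$. Also, $q_d(\eta,\eta w)\equiv\eta^\mu p_d(w)$ modulo $\eta^{\mu+1}$, where the $p_d$ are polynomials of degree at most $\mu$, not all zero. Therefore, in $\LL[[\eta,w]]$,
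\begin{equation}\label{eq.blowup}
\sum_{d\ge0}\eta^dr_d(a_i+\eta)\,w^d\equiv\eta^\mu\,\psi(w,\varphi(w))\pmod{\eta^{\mu+1}},
\end{equation}
where $\psi(w,X)\doteq\sum_dp_d(w)(h_i+X)^d$. The polynomial $\psi$ is nonzero, of degree at most $\mu$ in $w$ and at most $k$ in $X$.

Consider $\psi(X+X^{k+1},X)$. Distinct monomials $w^\alpha X^\beta$ of $\psi$ turn into polynomials of distinct degrees $(k+1)\alpha+\beta$, because $\beta\le k$. So $\psi(X+X^{k+1},X)$ is a nonzero polynomial of degree at most $(k+1)\mu+k$. Setting $X=\varphi(w)$ turns it into $\psi(w,\varphi(w))$. Since $\varphi$ has order one, $\psi(w,\varphi(w))$ has order at most $(k+1)\mu+k$ in $w$. By \eqref{eq.blowup}, $e\le(k+1)\mu+k$, which is (a).

By \eqref{eq.blowup} again, $\eta^\mu$ divides $\eta^er_e(a_i+\eta)$, so $\mu-e\le\ord_{a_i}r_e$. Summing the positive parts over $i$ gives (b).
\end{proof}

\section{Small-Support Monomials}\label{s.support}

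In this section we show that a bounded-read formula has a monomial of bounded support around any point where none of its factors vanishes. For convenience we allow subtraction gates here.

\begin{lemma}\label{lem.support}
For every $k$ there is an integer $m(k)$, at most a tower of twos of height $O(k)$, with the following property. Let a read-$k$ formula with gates $+,-,\times$ over any field compute a nonzero polynomial $f$, and let $c$ be a point at which no input of a product gate vanishes. Then $f(x+c)$ has a monomial with support of size at most $m(k)$.
\end{lemma}

The idea is to find many variables in which the formula is a short product of invertible matrices, and then to apply a rank argument.

\begin{proof}
Replacing each leaf $x_i$ by $x_i+c_i$, we may assume that $c=0$. Let $S$ be a support of minimum size, and set the variables outside $S$ to zero. Then $f$ is still nonzero, and it vanishes as soon as one more variable is set to zero. We derive a contradiction when $|S|$ is large.

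We repeatedly discard variables from consideration, without changing the formula. First keep a $1/k$ fraction of $S$ in which all variables have the same number of occurrences. For ease of notation we take that number to be $k$, and we number the occurrences of each variable from $1$ to $k$.

\emph{Step 1: a skeleton.} Do the following for $r=1,\dots,k$. Mark the $r$-th occurrences of the $N$ variables that remain. Walk down from the root, always entering a child with at least as many marked leaves as its sibling. This path $\pi_r$ ends in a marked leaf, and at least $\log_2N$ of the subformulas hanging off it contain a marked leaf. Choose one marked leaf in each of those subformulas and keep only the corresponding variables.

Call the union of $\pi_1,\dots,\pi_k$ the skeleton. None of its leaves is labeled by a remaining variable, and at most $k-1$ of its gates have both children in the skeleton. Its other internal gates form at most $2k-1$ downward paths, which we call runs. Each gate on a run has one \emph{hanging} subformula. For every $r$, a hanging subformula lies inside a subformula that hangs off $\pi_r$. It therefore involves at most $k$ of the remaining variables.

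\emph{Step 2: a monotone order.} Arrange the hanging subformulas on a line, run after run, and from top to bottom within each run. Every occurrence of a remaining variable now has a position on the line. Let $\ell\doteq2^{8k}$. We select $\ell+1$ variables, which we rename $x_1,\dots,x_{\ell+1}$, as follows. Select any remaining variable and discard the at most $k^2$ variables that share a position with it. Its positions cut the line into at most $k+1$ gaps. Keep a $(k+1)^{-k}$ fraction of the other variables such that, for each $r$, their $r$-th occurrences all lie in the same gap. Then repeat.

The selected variables have disjoint sets of positions. Moreover, for $i<j\le\ell$, no position of $x_i$ lies between the $r$-th occurrences of $x_j$ and $x_{\ell+1}$. Cut the line at the positions of $x_{\ell+1}$, and in each resulting interval list the indices of the variables $x_1,\dots,x_\ell$ in order of position. No entry $j$ has smaller entries on both sides, since one of the two would separate that occurrence of $x_j$ from the matching occurrence of $x_{\ell+1}$. So each list is first nonincreasing and then nondecreasing. Cutting also at the turning points and between the runs, we split the runs into at most $4k$ \emph{pieces}, along each of which $x_1,\dots,x_\ell$ appear in monotone order.

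\emph{Step 3: a rank bound.} Move all variables other than $x_1,\dots,x_\ell$ into the field. Represent a value $v$ on the skeleton by the column vector $(v,1)^{\mathsf T}$. A gate on a run, with hanging subformula $s$, acts on this vector by one of the matrices
\[
\begin{bmatrix}s&0\\0&1\end{bmatrix},\qquad\begin{bmatrix}\pm1&\pm s\\0&1\end{bmatrix}.
\]
This matrix involves at most one of $x_1,\dots,x_\ell$. By hypothesis, it is invertible when that variable is zero. The product of the matrices along a piece, transposed if the order is decreasing, thus has the form $B_1(x_1)\cdots B_\ell(x_\ell)$ with every $B_i(0)$ invertible.

A gate with both children in the skeleton acts bilinearly on their vectors. Hence $f$ is a multilinear function of the matrices of the pieces, that is, a linear function $\Lambda$ of their tensor product. This gives
\[
f=\Lambda\bigl(A_1(x_1)\cdots A_\ell(x_\ell)\bigr),
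\]
where the $A_i$ are square matrices of dimension at most $2^{4k}$ and every $A_i(0)$ is invertible. For $0\le i\le\ell$ let
\begin{align*}
Z_i&\doteq A_{i+1}(0)\cdots A_\ell(0),\\
U_i&\doteq A_1(x_1)\cdots A_i(x_i)\,Z_i,\\
V_i&\doteq Z_i^{-1}A_{i+1}(x_{i+1})\cdots A_\ell(x_\ell).
\end{align*}
For $i\le j$, the value $\Lambda(U_iV_j)$ is $f$ with $x_{i+1},\dots,x_j$ set to zero. It is nonzero for $i=j$ and zero for $i<j$. So the matrix $[\Lambda(U_iV_j)]_{i,j}$ has rank $\ell+1$ over the field of rational functions. On the other hand, the $U_i$ lie in a space of dimension at most $2^{8k}=\ell$, a contradiction.

Step 2 needs $(k+1)^{O(k\ell)}$ variables, and Step 1 takes $k$ logarithms. The bound on $m(k)$ follows.
\end{proof}

\section{Vanishing Order}\label{s.order}

We now prove Theorem~\ref{thm.order}. Fix $k$, $G$, and $h=G+\SV^{l_k}$ as in its statement. We use the orders $\nu_T$ for this $h$, with $\KK$ the field of rational functions in the seed variables of $h$.

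\subsection{Background}

We call every node of a formula a \emph{gate}, and identify it with its subformula and with the polynomial it computes. Let $\var(g)$ be the set of indices of the variables that occur in $g$, and let $|g|$ be the number of leaves of $g$ labeled by variables.

Fix a read-$k$ formula for $f\ne0$ with the fewest variable leaves and, subject to that, the fewest leaves. Every gate then depends on all variables that occur in it, since otherwise we could replace those occurrences by zero. No gate computes zero, since a highest such gate would feed into a sum and could be removed. In particular, the gates with $|g|=0$ are nonzero constants and have order zero.

\paragraph{Multipliers.}
Let $s$ be a subformula of $g$. The \emph{multipliers} of $s$ in $g$ are the gates off the path from $s$ to $g$ that feed into a product gate on that path above $s$. If $A$ is their product, then $g=A\cdot s+B$, where $B$ results from $g$ by replacing $s$ with zero. A variable of $s$ is \emph{private} to $s$ in $g$ if it occurs nowhere else in $g$. For such a variable $x_i$ we have
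\begin{equation}\label{eq.private}
\nabla_ig=A\cdot\nabla_is.
\end{equation}

For $j\in[n]$, a \emph{$j$-gate} is a gate in which $x_j$ occurs. A \emph{side gate} is a child of a $j$-gate that is not itself a $j$-gate. Distinct side gates are disjoint subformulas. A side gate inside a $j$-gate $g$ is \emph{active} in $g$ if one of its multipliers in $g$ is a $j$-gate. The sibling of a side gate is always a $j$-gate, so a side gate that feeds into a product is active. Let $\Act_j(g)$ be the set of nonconstant side gates that are active in $g$.

\paragraph{Levels and chains.}
Let $n_r(g)$ be the number of variables that occur at least $r$ times in $g$. The \emph{weight} and the \emph{level} of a nonconstant gate are
\[
W(g)\doteq|g|\prod_{r=2}^k\bigl(1+n_r(g)\bigr),\qquad\theta(g)\doteq\lfloor\log_2W(g)\rfloor.
\]
Note that $W(g)\le k(n+1)^k$. No factor of $W$ increases when we pass to a subformula, and the weights of disjoint subformulas of $g$ sum to at most $W(g)$. Hence at most one child of $g$ has the same level as $g$. The gates of each level thus form maximal downward paths, which we call \emph{chains}. Distinct chains of the same level lie in disjoint subformulas.

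We denote the chain of $g$ by $R(g)$, and the top gate, bottom gate, and level of a chain $R$ by $t_R$, $b_R$, and $\theta(R)$. For $g\in R$ we have $W(b_R)>W(g)/2$, so each factor of $W(b_R)$ exceeds half of the corresponding factor of $W(g)$. Consequently,
\begin{equation}\label{eq.chain}
|g|<2|b_R|,\qquad\text{and}\qquad n_k(g)\ge1\text{ implies }n_k(b_R)\ge1.
\end{equation}

\subsection{Base case}

The shift by $h$ takes care of the situations in which we will have no private variable to zoom in on.

\begin{lemma}\label{lem.base}
Let $g$ be a gate.
\begin{enumerate}
\item If $g$ is read-$(k-1)$, then $\nu_T(g)=0$ for every $T$.
\item If $g$ is a $j$-gate and all side gates that are active in $g$ are read-$(k-1)$, then $\nu_j(\nabla_jg)=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
View $\SV^{l_k}$ as a sum of $k$ independent copies of $\SV^{m(2k)}$, and let $h^{(q)}$ be $G$ plus the first $q$ copies. Each copy can be specialized to zero, so a polynomial that is nonzero at $h^{(q)}$ is nonzero at $h^{(q+1)}$. As $G$ hits read-$(k-1)$ formulas, part 1 follows from Proposition~\ref{prop.basic}(2).

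For part 2, replace the inactive side gates of $g$ by zero. The multipliers of an inactive side gate are free of $x_j$, so for every $j$-gate $A$ in $g$ the polynomial $\nabla_jA$ is unchanged, and in particular nonzero. Every input of a product gate is now either a $j$-gate or a subformula of an active side gate. The inputs of the second kind are nonzero at $h^{(0)}$.

We show by induction on $q$ that if $x_j$ occurs at most $q$ times in a $j$-gate $A$, then $\nabla_jA$ remains nonzero upon setting $x_l\gets h^{(q)}_l$ for all $l\ne j$. Let $A'$ be the lowest gate that contains all occurrences of $x_j$ in $A$. By \eqref{eq.private}, $\nabla_jA$ equals $\nabla_jA'$ times a product of active side gates, so it suffices to treat $A'$. If $A'$ is the leaf $x_j$, we are done.

Otherwise, every $j$-gate strictly below $A'$ has fewer than $q$ occurrences of $x_j$. By induction, no input of a product gate in $A'$ vanishes at $h^{(q-1)}$ when $x_j$ is left free. Take a fresh indeterminate $x_j'$, and move $x_j$, $x_j'$, and the seed variables of $h^{(q-1)}$ into the field. Then $A'-A'|_{x_j\gets x_j'}$ is a nonzero read-$2k$ formula to which Lemma~\ref{lem.support} applies at the point $h^{(q-1)}$. By Proposition~\ref{prop.sv}, this formula is nonzero at $h^{(q)}$. So $A'$ still depends on $x_j$ there, which completes the induction. Take $q=k$ and apply Proposition~\ref{prop.basic}(2).
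\end{proof}

\subsection{Order bound}

For a chain $R$, let $M_R$ be the product of the multipliers of $b_R$ in $t_R$. For $i\in\var(b_R)$ put
\[
Q_{R,i}\doteq M_R\cdot\nabla_ib_R.
\]
This polynomial has degree at most $k$ in each variable, and it depends on at most $|t_R|<2|b_R|$ variables. If $s\in R$ and $x_i$ is private to $b_R$ in $s$, then $\nabla_is$ divides $Q_{R,i}$ by \eqref{eq.private}. Hence
\begin{equation}\label{eq.divides}
\nu_T(s)\le\nu_T(\nabla_is)\le\nu_T(Q_{R,i})\qquad\text{whenever }i\in T.
\end{equation}
In this way one family of polynomials serves all gates of the chain. We track its average order. For $|T|\le1$ let
\[
\lambda_R(T)\doteq\frac1{|b_R|}\sum_{i\in\var(b_R)\setminus T}\bigl(\nu_{T\cup\{i\}}(Q_{R,i})+1\bigr),
\]
and abbreviate $\lambda_R(\{j\})$ as $\lambda_R(j)$. Our goal is the following bound, with $\Gamma$ as in \eqref{eq.param}.

\begin{lemma}\label{lem.main}
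Every chain $P$ satisfies $\lambda_P(\emptyset)\le\Gamma^{\theta(P)}$.
\end{lemma}

\paragraph{Ingredients.}
The proof has three ingredients. The first says that private variables can be rare only if the level jumps.

\begin{proposition}\label{prop.private}
Let $b$ be a nonconstant subformula of $g$, and let $p$ be the number of variables private to $b$ in $g$. Then $|g|\le\kappa\cdot\max(p,1)\cdot2^{\theta(g)-\theta(b)}$.
\end{proposition}

The second bounds the order of a gate in terms of its chain.

\begin{proposition}\label{prop.gate}
Let $s$ be a nonconstant gate, and let $T$ be disjoint from $\var(s)$ with $|T|\le1$. Then $\nu_T(s)\le C\,\lambda_{R(s)}(T)$.
\end{proposition}

The third controls the cancellations among the different occurrences of one variable. It is where the second pole comes in.

\begin{proposition}\label{prop.diff}
Let $g$ be a $j$-gate of level at most $\theta$ in which $x_j$ occurs at most $q$ times. Then
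\[
\nu_j(\nabla_jg)\le\sum_{s\in\Act_j(g)}\bigl(C\,2^{\theta-\theta(s)}\bigr)^q\,\lambda_{R(s)}(j).
\]
\end{proposition}

\paragraph{Combining ingredients.}
The side gates in Proposition~\ref{prop.diff} vary with $j$, so we cannot average over $j$ gate by gate. We average chain by chain instead.

\begin{proof}[Proof of Lemma~\ref{lem.main}]
We induct on $\theta\doteq\theta(P)$. Write $b\doteq b_P$. If $\theta=0$, then $b$ is a leaf and $M_P$ is a nonzero constant, so $\lambda_P(\emptyset)=1$.

Let $\theta\ge1$. The nonconstant proper subformulas of $b$, and the nonconstant multipliers in $M_P$, have level less than $\theta$. By the choice of $\Gamma$, for every $d\ge1$,
\begin{equation}\label{eq.decay}
(C2^d)^k\,\Gamma^{\theta-d}=C^k(16C^k)^{-d}\,\Gamma^\theta\le2^{-d}\,\Gamma^\theta/8.
\end{equation}
Any family $\mathcal S$ of disjoint nonconstant subformulas of $t_P$ satisfies $\sum_{s\in\mathcal S}2^{\theta(s)}\le W(t_P)<2^{\theta+1}$. If all of them have level less than $\theta$, then \eqref{eq.decay} gives
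\begin{equation}\label{eq.disjoint}
\sum_{s\in\mathcal S}\bigl(C\,2^{\theta-\theta(s)}\bigr)^k\,\Gamma^{\theta(s)}\le\Gamma^\theta/4.
\end{equation}
By definition,
\begin{equation}\label{eq.split}
\lambda_P(\emptyset)\le1+\frac1{|b|}\sum_{j\in\var(b)}\nu_j(M_P)+\frac1{|b|}\sum_{j\in\var(b)}\nu_j(\nabla_jb).
\end{equation}

Consider the first sum. Proposition~\ref{prop.gate} and the induction hypothesis give $\nu(M_P)\le C\sum_s\Gamma^{\theta(s)}$, where $s$ ranges over the nonconstant multipliers in $M_P$. Each has $2^{\theta-\theta(s)}\ge2$, so $\nu(M_P)\le\Gamma^\theta/8$ by \eqref{eq.disjoint}. The polynomial $M_P$ depends on at most $|t_P|-|b|<|b|$ variables. By Lemma~\ref{lem.zoom}(b), the first sum in \eqref{eq.split} contributes at most $2\nu(M_P)\le\Gamma^\theta/4$.

For the second sum, let $R$ be a chain of level less than $\theta$, and let
\[
\varepsilon_R(j)\doteq\frac1{|b_R|}\sum_{i\in\var(b_R)\setminus\{j\}}\bigl(\nu_{ij}(Q_{R,i})-\nu_i(Q_{R,i})\bigr)^+.
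\]
The induction hypothesis, together with Lemma~\ref{lem.zoom}(b) applied to each $Q_{R,i}$ with $T=\{i\}$, yields
\begin{equation}\label{eq.excess}
\lambda_R(j)\le\Gamma^{\theta(R)}+\varepsilon_R(j),\qquad\sum_{j\in[n]}\varepsilon_R(j)\le2|b_R|\,\Gamma^{\theta(R)}.
\end{equation}
For a fixed $j$, the gates in $\Act_j(b)$ are disjoint, so they belong to distinct chains. Proposition~\ref{prop.diff} with $q=k$, the first part of \eqref{eq.excess}, and \eqref{eq.disjoint} give
\[
\nu_j(\nabla_jb)\le\Gamma^\theta/4+\sum_R\bigl(C\,2^{\theta-\theta(R)}\bigr)^k\,\varepsilon_R(j),
\]
where $R$ ranges over all chains strictly below $b$. This range does not depend on $j$. The chains of any one level have $\sum_R|b_R|\le|b|$. By the second part of \eqref{eq.excess} and by \eqref{eq.decay}, the second sum in \eqref{eq.split} contributes at most
\[
\Gamma^\theta/4+\sum_{d=1}^{\theta}2\,(C2^d)^k\,\Gamma^{\theta-d}\le\Gamma^\theta/2.
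\]
Altogether, $\lambda_P(\emptyset)\le1+\tfrac34\Gamma^\theta\le\Gamma^\theta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.order}]
If $f$ is constant, then $\nu(f)=0$. Otherwise, apply Proposition~\ref{prop.gate} to the root with $T=\emptyset$, and then Lemma~\ref{lem.main}. We obtain $\nu(f)\le C\,\Gamma^{\theta(f)}\le E_k$.
\end{proof}

\paragraph{Proofs.}
It remains to establish the three ingredients.

\begin{proof}[Proof of Proposition~\ref{prop.private}]
Put $m_r\doteq p+1+n_r(g)$, and note that $m_{k+1}=p+1$. A variable with at least $r$ occurrences in $b$ is either private or has at least $r+1$ occurrences in $g$. So $1+n_r(b)\le m_{r+1}$. We claim that
\[
\frac{1+n_r(b)}{1+n_r(g)}\le\frac{2m_{r+1}}{m_r}\qquad\text{for }r\in[k].
\]
If $p\le1+n_r(g)$, this follows from $m_r\le2(1+n_r(g))$. Otherwise $m_r<2p\le2m_{r+1}$, and the left-hand side is at most one.

Multiplying over $r\in[k]$ and using $m_1\ge1+n_1(g)$, we get
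\[
\bigl(1+n_1(b)\bigr)\prod_{r=2}^k\frac{1+n_r(b)}{1+n_r(g)}\le2^k(p+1).
\]
As $|b|\le k\,n_1(b)$, it follows that $|g|\le k\,2^k(p+1)\,W(g)/W(b)$. Finally, $p+1\le2\max(p,1)$ and $W(g)/W(b)\le2\cdot2^{\theta(g)-\theta(b)}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop.gate}]
If $s$ is read-$(k-1)$, use Lemma~\ref{lem.base}(1). Otherwise, let $R\doteq R(s)$ and let $I$ index the variables private to $b_R$ in $s$. By \eqref{eq.chain}, some variable occurs $k$ times in $b_R$, so $I$ is nonempty. Proposition~\ref{prop.private} gives $|b_R|\le|s|\le\kappa|I|$. For every $i\in I$, Lemma~\ref{lem.zoom}(a) and \eqref{eq.divides} give
\[
\nu_T(s)\le(k+1)\bigl(\nu_{T\cup\{i\}}(Q_{R,i})+1\bigr).
\]
Averaging over $I$ yields $\nu_T(s)\le(k+1)\kappa\,\lambda_R(T)\le C\,\lambda_R(T)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop.diff}]
Write $\rho_s\doteq2^{\theta-\theta(s)}\ge1$ and $\lambda_s\doteq\lambda_{R(s)}(j)$. We may assume that $\lambda_s$ is finite for all $s\in\Act_j(g)$, and we induct on $q$. Note that $\Act_j(g')\subseteq\Act_j(g)$ for every $j$-gate $g'$ inside $g$.

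Let $g'$ be the lowest gate that contains all occurrences of $x_j$ in $g$. By \eqref{eq.private}, $\nabla_jg$ equals $\nabla_jg'$ times a product of active side gates outside $g'$. By Proposition~\ref{prop.gate}, each nonconstant one has $\nu_j(s)\le C\lambda_s$, which its own term in the sum covers. We may thus assume that $g=g'$. If $g$ is the leaf $x_j$, then $\nu_j(\nabla_jg)=0$. Otherwise $q\ge2$, and both children $g_1,g_2$ of $g$ are $j$-gates with fewer than $q$ occurrences of $x_j$.

\emph{Case $g=g_1\times g_2$.} By Proposition~\ref{prop.basic}(3,4), $\nu_j(\nabla_jg)\le k\,\nu_j(\nabla_jg_1)+\nu_j(\nabla_jg_2)$. The sets $\Act_j(g_1)$ and $\Act_j(g_2)$ are disjoint and $k\le C$, so the induction hypothesis gives the bound.

\emph{Case $g=g_1+g_2$.} If all active side gates are read-$(k-1)$, then $\nu_j(\nabla_jg)=0$ by Lemma~\ref{lem.base}(2). Otherwise, choose $s^*\in\Act_j(g)$ so as to maximize the number of variables private to $b_{R(s^*)}$ in $g$. Let $R\doteq R(s^*)$, and let $I$ index those variables. By \eqref{eq.chain}, $I$ is nonempty. Put $\tau\doteq|g|/|I|\ge1$. By maximality, Proposition~\ref{prop.private} applied to $b_{R(s)}$ shows that
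\begin{equation}\label{eq.tau}
\tau\le\kappa\rho_s\qquad\text{for every }s\in\Act_j(g).
\end{equation}

Let $A$ be the product of the multipliers of $s^*$ in $g$. As $s^*$ is active, at least one of them is a $j$-gate. As $g$ is a sum, each of them lies inside $g_1$ or $g_2$. So the multipliers that are $j$-gates have fewer than $q$ occurrences of $x_j$. The other multipliers are side gates that feed into products, and hence are active. By Proposition~\ref{prop.basic}(1,3,4), $\nu_j(\nabla_jA)$ is at most $k$ times the sum of $\nu_j(\nabla_jA')$ over the multipliers $A'$ of the first kind, plus the sum of $\nu_j(s)$ over the multipliers $s$ of the second kind. The multipliers are disjoint from each other and from $s^*$. The induction hypothesis and Proposition~\ref{prop.gate} therefore give
\begin{equation}\label{eq.A}
\nu_j(\nabla_jA)\le k\sum_{s\in\Act_j(g)\setminus\{s^*\}}(C\rho_s)^{q-1}\lambda_s.
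\end{equation}

Now let $i\in I$. By \eqref{eq.private}, and since $s^*$ is free of $x_j$, we have $\nabla_i\nabla_jg=\nabla_jA\cdot\nabla_is^*$. Lemma~\ref{lem.zoom}(a) with $T=\{j\}$, Proposition~\ref{prop.basic}(1,3), and \eqref{eq.divides} imply
\[
\nu_j(\nabla_jg)\le(k+1)\bigl(\nu_{ij}(\nabla_jA)+\nu_{ij}(Q_{R,i})+1\bigr).
\]
We average over $i\in I$. The polynomial $\nabla_jA$ is the same for all $i$, has degree at most $k$ in each variable, and depends on at most $|g|$ variables. By Lemma~\ref{lem.zoom}(b), the average of $\nu_{ij}(\nabla_jA)$ is at most $(1+\tau)\,\nu_j(\nabla_jA)\le2\tau\,\nu_j(\nabla_jA)$. The average of $\nu_{ij}(Q_{R,i})+1$ is at most $(|b_R|/|I|)\,\lambda_{s^*}\le\tau\lambda_{s^*}$. With \eqref{eq.A}, \eqref{eq.tau}, and $C=2k(k+1)\kappa$, we conclude that
\[
\nu_j(\nabla_jg)\le2k(k+1)\,\tau\sum_{s\in\Act_j(g)}(C\rho_s)^{q-1}\lambda_s\le\sum_{s\in\Act_j(g)}(C\rho_s)^q\lambda_s.\qedhere
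\]
\end{proof}

\end{document}
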